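\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\view}{\operatorname{view}}
\newcommand{\E}{\mathbb E}
\newcommand{\ve}{\varepsilon}

\title{The Curse of Dimensionality for Indexing Schemes\\ Built in Small Depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove the curse of dimensionality conjecture, in the cell probe model, for all indexing schemes that can be built by polynomial size circuits of depth $(1-\Omega(1))\log n/\log\log n$. The search algorithm is arbitrary, and no complexity hypothesis is used. Let the $n$ datapoints and the query be uniformly random in $\{0,1\}^d$, where $d=\omega(\log n)$ and $d=n^{o(1)}$. If the index is built by a circuit of size $S$ and depth $h$ with $(\log S)^h=n^{o(1)}$, and occupies space $2^{o(d)}$, then finding the nearest neighbour with constant probability takes $n^{1-o(1)}$ probes. For $c$-approximate search by such a scheme in space $n^{1+\xi}$ and time $n^\tau$, we obtain $c\sqrt\tau+(c-1)\sqrt\xi\geq\sqrt{2c-1}$, which is exactly the trade-off achieved by hashing. Both bounds survive if the construction is given parameters learned from the data by an unrestricted computation.
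\end{abstract}

\section*{Introduction}

Exact nearest neighbour search among $n$ points of the Hamming cube $\{0,1\}^d$ has two obvious solutions: scan the dataset, or tabulate all $2^d$ answers. The \emph{curse of dimensionality conjecture} \cite{Indyk} says that, once $d$ is much larger than $\log n$, no indexing scheme combines space polynomial in $n$ with query time polynomial in $d$.

The known evidence is of three kinds. There are unconditional bounds for all schemes, but these do not exceed $O(d)$ probes. There are much stronger bounds under unproved hypotheses. Finally, there are strong unconditional bounds for prescribed ways of searching, such as Pestov's $\Omega(n^{1/4})$ bound for metric trees \cite{Pestov}. That paper leaves open the case of walks on the Delaunay graph, and explains why its method does not reach randomized or approximate search.

Here we leave the search completely free and restrict only the parallel complexity of \emph{building} the index. Suppose an index of $M$ bits is computed from the dataset by an unbounded fan-in circuit of size $S$ and depth $h$. We show that any algorithm which finds the nearest neighbour of a random query in a random dataset with constant probability must read
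\begin{equation}\label{eq:intro}
\Omega\left(\frac{n^{1-3\sqrt{(\log M)/d}}}{d^{8}\,(C\log S)^{h+2}}\right)
\end{equation}
bits of the index, where $C$ is an absolute constant (Theorem \ref{th:exact}). This proves the conjecture for polynomial size circuits of depth up to $(1-\Omega(1))\log n/\log\log n$. If $(\log S)^h=n^{o(1)}$, more is true: time $n^{1-\Omega(1)}$ requires space $2^{\Omega(d)}$. The latter class contains hash tables, trees with splits chosen from samples, proximity graphs including the Delaunay graph, and everything that polynomially many processors can build in time $o(\log n/\log\log n)$.

For this class the same proof yields the whole time--space trade-off of Andoni, Laarhoven, Razenshteyn and Waingarten \cite{ALRW} as a lower bound for approximate search (Theorem \ref{th:approx}). It was known for data-independent lists of points, and for cell probe algorithms making one or two probes. To our knowledge, ours are the first unconditional bounds for nearest neighbour search that are superpolynomial in $d$, allow arbitrary polynomial space, and assume nothing about the search algorithm.

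The idea is to give each datapoint an independent ``ghost'' which could have been sampled in its place, and to put the query near one of the ghosts. A correct algorithm must be able to tell whether that ghost is in the dataset. After a random restriction, each bit of the index consults only a few of the $n$ pairs. By concentration of measure, the algorithm cannot locate a bit that consults the right pair much faster than by guessing.

We do not prove the conjecture for unrestricted preprocessing. The Conclusion explains why the method stops where it does.

\section{General framework for similarity search}

The \emph{domain} is $\Omega=\{0,1\}^d$, with the Hamming distance $\dist$ and the uniform probability measure $\mu$. A \emph{dataset} is a sequence $X=(x_1,\ldots,x_n)\in\Omega^n$. Given a query $q\in\Omega$, \emph{exact search} must name a datapoint at distance $\dist(q,X)=\min_i\dist(q,x_i)$ from $q$, and \emph{$c$-approximate search} must name one at distance at most $c\cdot\dist(q,X)$. A datapoint may be named by its index or by its coordinates. We write $[n]=\{1,\ldots,n\}$ and $\log=\log_2$.

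In the \emph{cell probe model} \cite{Yao}, an indexing scheme assigns to each dataset a table of bits. The search algorithm knows $q$, reads at most $t$ bits of the table adaptively, and answers. Computation is free. Reading cells of $w$ bits instead changes time and space by a factor of at most $w$, which does not affect our exponents when $w=n^{o(1)}$.

A \emph{randomized} scheme is a probability distribution on deterministic schemes with the same parameters. Thus construction and search may share unlimited randomness. We prove our bounds for fixed input distributions, so by averaging it is enough to treat deterministic schemes.

\section{Indexing schemes of small depth}\label{s:model}

A \emph{circuit of size $S$} on $\Omega^n$ consists of at most $S$ tests and gates.
\begin{itemize}
\item A \emph{test} is an arbitrary Boolean function of at most $\log S$ datapoints with fixed indices. For instance, it may read one coordinate, or compare two distances.
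\item A \emph{gate} is the AND or the OR of any number of tests, earlier gates, and their negations.
\end{itemize}
The \emph{depth} $h$ is the largest number of gates on a path. A table of $s$ bits is \emph{built} by the circuit if each bit is the value of a test or a gate. We always assume $S\geq n$, $h\geq1$ and $s\geq2$. No uniformity is required.

Many indexes use parameters fitted to the whole dataset. To allow for these, we let the search begin with an unrestricted \emph{routing stage}. A scheme with parameters $(a,p,s,t,S,h)$ operates as follows.
\begin{enumerate}
\item A party who knows $q$ and a party who knows $X$ exchange messages, of lengths fixed in advance. The first sends $a$ bits in total, forming a string $\sigma$. The replies of the second form a string $R_\sigma(X)\in\{0,1\}^p$. Both have unlimited computing power.
\item To each pair $(\sigma,\pi)\in\{0,1\}^a\times\{0,1\}^p$ there corresponds a circuit $C_{\sigma,\pi}$ of size $S$ and depth at most $h$, with $s$ output bits. The index holds the $2^a$ tables
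\[D_\sigma(X)=C_{\sigma,R_\sigma(X)}(X).\]
\item Knowing $q$, $\sigma$ and $R_\sigma(X)$, an arbitrary adaptive algorithm reads at most $t$ bits of $D_\sigma(X)$ and answers.
\end{enumerate}
The \emph{space} of the scheme is $M=2^as$. Memory used for routing is not charged. We denote by $\view(q,X)$ the routing messages together with the addresses and values of the bits read. The answer is a function of $q$ and $\view(q,X)$.

The case $a=p=0$ is the one described in the Introduction. We call a family of schemes \emph{shallow} if
\[(\log S)^h=n^{o(1)}.\]
This holds for constant depth and size $2^{n^{o(1)}}$, and also for polynomial size and depth $o(\log n/\log\log n)$.

\section{Examples of indexing schemes}

In these examples $d=n^{o(1)}$ and the tables have polynomial size. Only the construction needs describing, since any search procedure is allowed.

\begin{example}[Lists of points]\label{ex:lists}
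For each of a family of subsets of $\Omega$, store the first $\ell$ datapoints that belong to it. Each stored bit is an OR, over the $n^{O(\ell)}$ possible lists of indices, of an AND of tests verifying the list and the bit. For $\ell=n^{o(1)}$ this is shallow. A list of any length can be stored with pointers, since the next index whose point lies in a given set is computed in the same way. This covers locality-sensitive hashing and filtering.
\end{example}

\begin{example}[Trees]
Consider a partition tree of height $H$ in which the decision function at a node is computed, by any rule, from the first $\ell$ datapoints that reach the node. Guess the at most $\ell H$ indices used along a branch. Given the guess, whether $x_i$ reaches a node of the branch is a test on $\ell H+1$ points, so one AND gate verifies the guess. The depth is $2$ and $\log S=O(\ell H\log n)$. This covers $vp$-trees, $k$-$d$ trees and random projection trees with sample medians, when $\ell H=n^{o(1)}$. The decision functions need not be Lipschitz.
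\end{example}

\begin{example}[Graphs]
A relation on datapoints defined by a fixed first-order formula, with arbitrary atomic predicates, is built in constant depth and polynomial size. The Gabriel graph and the relative neighbourhood graph are of this kind. The $\ell$-nearest neighbour graph needs constant depth and size $n^{O(\ell)}$. For the Delaunay graph, which underlies spatial approximation \cite{Navarro}, guess two equal or adjacent points of $\Omega$, and check that they lie in the Voronoi cells of $x_i$ and $x_j$ respectively. This takes depth $2$ and size $2^{O(d)}n^{O(1)}$, so it is shallow too.
\end{example}

\begin{example}[Parallel algorithms]
A concurrent-read concurrent-write parallel machine with polynomially many processors and running time $T$ is simulated by a circuit of polynomial size and depth $O(T)$ \cite{SV}. So any index that it builds in time $o(\log n/\log\log n)$ is shallow.
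\end{example}

\begin{example}[Learned parameters]\label{ex:learned}
With $a=0$, the reply is any $p$-bit summary of the dataset, such as optimal pivots, cluster centres, or the weights of a trained network. The circuit may depend on it arbitrarily. With $a=\ell\lceil\log s'\rceil$ and $p=\ell w$, the routing stage can make $\ell$ adaptive probes to an unrestricted data structure with $s'$ cells of $w$ bits.
\end{example}

\section{Curse of dimensionality}

\begin{conjecture}[cf.\ \cite{Indyk,Pestov}]\label{conj}
Let $d=\omega(\log n)$ and $d=n^{o(1)}$. No cell probe scheme for exact nearest neighbour search in $\{0,1\}^d$ has space $n^{O(1)}$ and query time $d^{O(1)}$.
\end{conjecture}

For unrestricted schemes with $s$ cells, work of Borodin, Ostrovsky and Rabani \cite{BOR} and of Barkol and Rabani \cite{BR} led to the bound of $\Omega(d/\log s)$ probes. P\u atra\c scu and Thorup \cite{PT} improved it to $\Omega(d/\log(sd/n))$; see also \cite{PTW}. Nearly linear time bounds for polynomial space are known for computationally bounded search algorithms under a non-uniform version of the Strong Exponential Time Hypothesis. The recent paper \cite{GGKS} proves results of this kind and surveys the subject.

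Unconditional polynomial bounds have been proved when the form of the search is prescribed. Besides metric trees \cite{Pestov}, this was done for pivot tables \cite{VP}, for decision trees solving partial match \cite{Patrascu}, for data-dependent hashing with succinctly described hash functions \cite{AR}, and for data-independent lists of points \cite{ALRW,AJW}. For graph traversal see \cite{Daliri,Lu}. Several of these models allow unlimited preprocessing, so they are not all special cases of ours. In ours, the algorithm may combine the bits it reads in any way, and the bits need not encode individual datapoints.

\section{Concentration of measure}

Let $0<\rho<1$. A pair $(q,y)\in\Omega^2$ is \emph{$\rho$-correlated} if $q\sim\mu$ and $y$ is obtained by flipping each coordinate of $q$ independently with probability $(1-\rho)/2$. The definition is symmetric in $q$ and $y$.

We use concentration in the following form, which is the two-function hypercontractivity theorem \cite[Chapters 9 and 10]{ODonnell} for indicator functions. It has been a tool for nearest neighbour lower bounds since \cite{MNP}; see also \cite{PTW,ALRW}.

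\begin{theorem}\label{th:hyper}
For $u>0$ put $\alpha=1/(1+u)$ and $\beta=u/(u+\rho^2)$. If $(q,y)$ is $\rho$-correlated, then for all $A,B\subseteq\Omega$,
\[\Pr[q\in A,\ y\in B]\leq\mu(A)^\alpha\mu(B)^\beta.\]
\end{theorem}

With the same $\alpha$ and $\beta$, define
\[\Phi_\rho(M,t,\theta)=\inf_{u>0}M^{1-\alpha}t^\alpha\theta^\beta.\]
This function is nondecreasing in $M$, $t$ and $\theta$. Throughout, we put
\[\gamma=3\sqrt{(\log M)/d}.\]

\begin{lemma}\label{l:phi}
Let $\rho^2\leq3(\ln n)/d$, $M\geq2$ and $K\geq1$, and let $t\geq0$ be an integer. Then $\Phi_\rho(M,t,K/n)\leq tKn^{\gamma-1}$.
\end{lemma}

\begin{proof}
Since $1-\alpha\leq u$ and $1-\beta\leq\rho^2/u$, the left side is at most $M^un^{\rho^2/u}\,tK/n$. For $u=\rho\sqrt{\ln n/\ln M}$,
\[M^un^{\rho^2/u}=\exp\bigl(2\rho\sqrt{\ln n\ln M}\bigr)\leq n^{\sqrt{12(\ln M)/d}}\leq n^\gamma,\]
because $12\ln2<9$.
\end{proof}

\section{Workload assumptions}

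From now on $n\to\infty$, with
\[d=\omega(\log n),\qquad d=n^{o(1)}.\]
In the \emph{uniform workload}, the query and the $n$ datapoints are independent with law $\mu$. This is the model of \cite{Pestov} on the Hamming cube.

We compare it with a workload containing a planted neighbour. Let $X\sim\mu^n$, a uniform index $I\in[n]$, and a $\rho$-correlated pair $(q,y)$ be independent. Let $X'$ be $X$ with $x_I$ replaced by $y$. Then $(q,X)$ is the uniform workload, and $(q,X')$ is the \emph{planted workload}. The \emph{advantage} $\Delta_\rho$ of a scheme is the total variation distance between the laws of
\[\bigl(q,y,I,\view(q,X)\bigr)\quad\text{and}\quad\bigl(q,y,I,\view(q,X')\bigr).\]

On input $(q,X)$, an answer given as an index equals $I$ with probability at most $1/n$. An answer given by coordinates equals $y$ with probability at most $((1+\rho)/2)^d$. If $\rho$ is bounded away from $1$, this is at most $1/n$ for large $n$. Hence
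\begin{equation}\label{eq:planted}
\Pr[\text{the scheme names the planted point on input }(q,X')]\leq\Delta_\rho+1/n.
\end{equation}

\section{Query radius}

The next lemma shows that exact search forces a noticeable advantage, even at a correlation which tends to zero.

\begin{lemma}\label{l:radius}
The following hold for large $n$.
\begin{enumerate}
\item[(a)] There is $\rho>0$ with $\rho^2\leq2(\ln n)/d$ such that every scheme solves exact search on the uniform workload with probability at most $(d+1)^3\Delta_\rho+o(1)$.
\item[(b)] Let $\rho^2=3(\ln n)/d$. There is a radius $r_*$ such that $\dist(q,y)\leq r_*<\dist(q,X)$ with probability $1-o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $V(r)$ be the measure of a closed ball of radius $r$. Take the least integer $r$ with $V(r)\geq d/n$. Then $1\leq r<d/2$ and
\[V(r)\leq(d+1)V(r-1)<d(d+1)/n.\]
Put $\rho=1-2r/d$. Hoeffding's inequality gives $V(r)\leq e^{-\rho^2d/2}$, so $\rho^2\leq2(\ln n)/d$.

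The density of a $\rho$-correlated pair with respect to $\mu\times\mu$ is $L(\dist(q,y))$, where $L(j)=(1+\rho)^{d-j}(1-\rho)^j$ decreases with $j$. The distance of such a pair is binomial with parameters $d$ and $r/d$, so its most likely value is $r$. Therefore $L(r)V(r)\geq1/(d+1)$, and $L(r)\geq n/(d+1)^3$.

Let $E_i$ be the event that, on the uniform workload, the scheme names $x_i$ and $\dist(q,x_i)\leq r$. By a change of measure, the left side of \eqref{eq:planted} is at least $(L(r)/n)\sum_i\Pr[E_i]$. Also $\Pr[\dist(q,X)>r]\leq(1-d/n)^n\leq e^{-d}$. So the probability of success is at most
\[e^{-d}+\sum_i\Pr[E_i]\leq e^{-d}+(d+1)^3(\Delta_\rho+1/n).\]

(b) Put $\rho_*=\sqrt{5(\ln n)/(2d)}$ and $r_*=(1-\rho_*)d/2$. By Hoeffding's inequality, $\Pr[\dist(q,X)\leq r_*]\leq n\cdot n^{-5/4}$ and $\Pr[\dist(q,y)>r_*]\leq e^{-(\rho-\rho_*)^2d/2}=n^{-\Omega(1)}$.
\end{proof}

\section{A first lower bound}

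We borrow from Vapnik and Chervonenkis \cite{VC} the device of a \emph{ghost sample} $Y=(y_1,\ldots,y_n)$, an independent copy of $X$. In the next lemma, short lists of indices are drawn up with full knowledge of both samples. The query must choose among them without seeing the ghosts.

\begin{lemma}[``Ghost Lemma'']\label{l:ghost}
Let $X,Y\sim\mu^n$, a uniform index $I\in[n]$, and an auxiliary random variable $\zeta$ be independent. Obtain $q$ from $y_I$ by independent flips, so that $(q,y_I)$ is $\rho$-correlated. Let $F_1,\ldots,F_M\subseteq[n]$ be sets of size at most $K$, determined by $(X,Y,\zeta)$. Let $J\subseteq[M]$ be a set of size at most $t$, determined by $(q,X)$. Then
\[\Pr\Bigl[I\in\bigcup_{j\in J}F_j\Bigr]\leq\Phi_\rho(M,t,K/n).\]
\end{lemma}

\begin{proof}
Fix $X$, and let $A_j=\{q\colon j\in J(q,X)\}$. Then $\sum_j\mu(A_j)\leq t$.

Given also $I$, $\zeta$ and the ghosts other than $y_I$, let $B_j$ be the set of values of $y_I$ for which $I\in F_j$. The pair $(q,y_I)$ is still $\rho$-correlated. By Theorem \ref{th:hyper}, the conditional probability that $j\in J$ and $I\in F_j$ is at most $\mu(A_j)^\alpha\mu(B_j)^\beta$.

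Now average, keeping $X$ fixed. Since $I$ is independent of $F_j$, we have $\E\,\mu(B_j)=\Pr[I\in F_j]\leq K/n$. Using concavity twice, the probability in question is at most
\[\sum_j\mu(A_j)^\alpha(K/n)^\beta\leq M^{1-\alpha}t^\alpha(K/n)^\beta.\qedhere\]
\end{proof}

It is useful to generate the two samples as follows. Draw a \emph{pool} $Z=(z_i^0,z_i^1)_{i\in[n]}$ of $2n$ independent points with law $\mu$, and an independent uniform string $b\in\{0,1\}^n$. Set
\begin{equation}\label{eq:pool}
x_i=z_i^{b_i},\qquad y_i=z_i^{1-b_i}.
\end{equation}
Then $X$, $Y$ and $b$ are independent, and together they determine $Z$. Once $Z$ is fixed, anything computed from $X$ is a function of $b$.

As a first application, which is not needed later, we treat arbitrary preprocessing combined with pruning of the usual kind. Suppose an index consists of $M\geq2$ \emph{records} $G_j(X)\in\{0,1\}^p$, which are arbitrary functions of $X$. Say that record $j$ \emph{rules out} $(i,y)\in[n]\times\Omega$ if no dataset with $i$-th point $y$ gives $G_j$ the value $G_j(X)$. A search \emph{prunes locally} on $(q,X)$ if every $(i,y)$ with $\dist(q,y)<\dist(q,X)$ is ruled out by a single record that the search consults.

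\begin{theorem}\label{th:local}
Suppose a search consults at most $t$ records, and prunes locally on the uniform workload with probability $\Omega(1)$. Then $t\,(p+\log(Mn))=\Omega(n^{1-\gamma})$.
\end{theorem}

\begin{proof}
Let $F_j$ be the set of $i$ such that record $j$ rules out $(i,y_i)$. For fixed $Z$, every string giving $G_j$ the same value as $b$ agrees with $b$ on $F_j$. So the level set of $G_j$ containing $b$ has measure at most $2^{-|F_j|}$ in $\{0,1\}^n$. There are at most $2^p$ level sets, whence $\Pr[|F_j|>K]\leq2^{p-K}$.

Take $K=p+\log(Mn)$, and replace each $F_j$ larger than $K$ by the empty set. With probability at least $1-1/n$ nothing changes. Let $\rho^2=3(\ln n)/d$. By Lemma \ref{l:radius}(b) and the hypothesis, with probability $\Omega(1)$ the index $I$ lies in $F_j$ for a consulted record $j$. By Lemmas \ref{l:ghost} and \ref{l:phi}, this probability is at most $tKn^{\gamma-1}$.
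\end{proof}

For example, take a metric tree of polynomial size whose bins are the regions cut out by the signs of the decision functions. Let the record of a leaf list the functions and signs on its branch, and the contents of its bin. The standard search visits every bin meeting the open query ball, so it prunes locally. If the records have $n^{o(1)}$ bits, it must visit $n^{1-o(1)}$ leaves, however the tree was chosen.

This argument does not apply to a general algorithm. Several bits can jointly determine $b_I$ although none of them says anything about it alone. Also, an algorithm which may err need not rule anything out. To handle both difficulties we use the way the index is built.

\section{Random restrictions}

A \emph{$\lambda$-restriction} of a set of Boolean variables leaves each one free with probability $\lambda$, and otherwise fixes it to a uniform bit, all independently. A family of Boolean functions is \emph{$(D,k)$-simple} if there is one decision tree of depth at most $D$, at each leaf of which every function of the family has a decision tree of depth at most $k$.

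\begin{theorem}[H\aa stad's multi-switching lemma \cite{Hastad}; see also \cite{ST}]\label{th:switch}
There is an absolute constant $C_0\geq1$ with the following property. Consider at most $S$ formulas in conjunctive normal form, with clauses of width at most $k$, where $k\geq\log(2S)$. For every integer $D\geq1$, the probability that they are not $(D,k)$-simple after a $\lambda$-restriction is at most $S(C_0\lambda k)^D$.
\end{theorem}

We need a standard consequence for circuits with many outputs. A sharper version, building on work of Rossman, is in \cite{BKST}. From now on, put
\[k=\lceil\log(2S)\rceil,\qquad\lambda=(2C_0k)^{-h}.\]

\begin{lemma}\label{l:switch}
Fix a pool $Z$, a circuit of size $S$ and depth at most $h$, and an integer $m\geq1$. After a $\lambda$-restriction of $b$, the family of all tests and gates is $((2^h-1)m,k)$-simple, except with probability at most $hS2^{-m}$.
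\end{lemma}

\begin{proof}
Apply $h$ successive restrictions with parameter $1/(2C_0k)$. A test depends on at most $k$ bits of $b$, so initially the tests are $(0,k)$-simple.

Suppose that after $i-1$ restrictions the tests and the gates of depth less than $i$ are $(D_{i-1},k)$-simple. At each leaf of their common tree, each gate of depth $i$, or its negation, has a conjunctive normal form of width $k$. Apply Theorem \ref{th:switch} at each of the at most $2^{D_{i-1}}$ leaves, with $D=D_{i-1}+m$, to the next restriction of the variables not fixed by that leaf. The total probability of failure is at most $2^{D_{i-1}}S2^{-D}=S2^{-m}$.

If there is no failure, restrict the old tree and attach the new trees to its surviving leaves. We may then take $D_i=2D_{i-1}+m$. Since $D_0=0$, this gives $D_h=(2^h-1)m$.
\end{proof}

The routing stage conditions $b$ on an arbitrary event. We deal with this by the decomposition into dense pieces from \cite{GLMWZ}, which was applied to algorithms with advice in \cite{CDGS}, following the presampling idea of \cite{Unruh}.

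Let $0<\delta<1$, and let $\Lambda$ be a finite set. For nonempty $B\subseteq\{0,1\}^\Lambda$, write $\Pr_B$ for the uniform distribution on $B$. We call $B$ a \emph{$\delta$-dense piece with fixed set $F\subseteq\Lambda$} if the coordinates in $F$ are constant on $B$, and every pattern on every $J\subseteq\Lambda\setminus F$ has $\Pr_B$-probability at most $2^{-(1-\delta)|J|}$.

\begin{lemma}\label{l:dense}
\begin{enumerate}
\item[(a)] Let $\{0,1\}^\Lambda$ be partitioned into at most $2^r$ classes, and let $0<\eta<1$. After discarding a set of measure at most $\eta$, one can partition each class into $\delta$-dense pieces whose fixed sets have size at most $(r+\log(1/\eta))/\delta$.
\item[(b)] Let $B$ be a $\delta$-dense piece, and let $U\supseteq B$ be the subcube obtained by fixing only its fixed set. If an event $E$ is decided by a decision tree of depth $T$, then $|\Pr_B[E]-\Pr_U[E]|\leq\delta T$.
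\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $A$ be what remains of a class. If its measure is less than $\eta2^{-r}$, discard it. Otherwise choose a maximal set $F$ on which some pattern has $\Pr_A$-probability at least $2^{-(1-\delta)|F|}$. The empty set qualifies, so such an $F$ exists. Let $B$ be the part of $A$ showing this pattern. By maximality, $B$ is $\delta$-dense with fixed set $F$. Its measure lies between $\eta2^{-r}2^{-(1-\delta)|F|}$ and $2^{-|F|}$, which gives the bound on $|F|$. Remove $B$ and repeat.

(b) Each leaf has $\Pr_B$-probability at most $2^{\delta T}$ times its $\Pr_U$-probability. So $\Pr_B[E]-\Pr_U[E]\leq1-2^{-\delta T}\leq\delta T$. The same holds for the complement of $E$.
\end{proof}

\section{Lower bounds for arbitrary search algorithms}

All our main results follow from one estimate of the advantage.

\begin{theorem}\label{th:main}
Consider a scheme with parameters $(a,p,s,t,S,h)$ and space $M=2^as$. Let $0<\rho,\ve<1$, and put
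\[m=\Bigl\lceil a+p+\log\frac{hS}{\lambda\ve}\Bigr\rceil,\qquad P=\frac{2^hm(tk+1)}{\ve}.\]
Then
\[\Delta_\rho\leq7\ve+\frac2\lambda\Bigl(\Phi_\rho(M,t,k/n)+\Phi_\rho(2^a,1,P/n)\Bigr).\]
\end{theorem}

\begin{proof}
\emph{Step 1: one experiment for both workloads.}
Choose independently a pool $Z$, a uniform string $b$, a uniform index $I$, and a set $\Lambda\subseteq[n]$ containing each element independently with probability $\lambda$. Define $X$ and $Y$ by \eqref{eq:pool}. Put $y=z_I^1$, and obtain $q$ from $y$ by independent flips, so that $(q,y)$ is $\rho$-correlated.

Denote this distribution by $\mathsf Q$. Let $\mathsf P$ be $\mathsf Q$ conditioned on $I\in\Lambda$, an event of probability $\lambda$. Let $\mathsf P_0$ and $\mathsf P_1$ be $\mathsf P$ conditioned on $b_I=0$ and on $b_I=1$. Under $\mathsf P_0$, the dataset has law $\mu^n$ and is independent of $(q,y,I)$. Under $\mathsf P_1$, it is the planted dataset. Thus it suffices to bound $\mathsf P_0[E]-\mathsf P_1[E]$ for an arbitrary event $E$ determined by $(q,y,I,\view(q,X))$.

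Let $\Gamma$ consist of $Z$, $\Lambda$ and the bits of $b$ outside $\Lambda$. Given $(\Gamma,I,q)$, the remaining bits $b_\Lambda$ are uniform in $\{0,1\}^\Lambda$ under $\mathsf P$, and they include $b_I$.

\medskip\noindent
\emph{Step 2: simplifying the index.}
Call $\Gamma$ \emph{regular} if each of the $2^{a+p}$ circuits $C_{\sigma,\pi}$, as a family of functions of $b_\Lambda$, is $((2^h-1)m,k)$-simple. By Lemma \ref{l:switch}, this fails with $\mathsf Q$-probability at most $2^{a+p}hS2^{-m}\leq\lambda\ve$. So it fails with probability at most $\ve$ under $\mathsf P$. The same holds under $\mathsf P_0$, since $b_I$ is independent of $\Gamma$ under $\mathsf P$.

Fix a regular $\Gamma$ and a string $\sigma$. Partition $\{0,1\}^\Lambda$ according to the reply $\pi=R_\sigma(X)$ and the leaf reached in the common tree of $C_{\sigma,\pi}$. There are at most $2^{p+(2^h-1)m}$ classes. On each class, each bit of $D_\sigma(X)$ agrees with a decision tree of depth at most $k$ in $b_\Lambda$.

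Apply Lemma \ref{l:dense}(a) with $\delta=\ve/(tk+1)$ and $\eta=\ve2^{-a}$, and call the resulting pieces \emph{$\sigma$-pieces}. Their fixed sets have size at most
\[\frac{p+(2^h-1)m+a+\log(1/\ve)}{\delta}\leq\frac{2^hm}{\delta}=P.\]
We choose all these trees and pieces as functions of $\Gamma$ alone, without reference to $I$ or $q$.

For each $\sigma$, let $F_\sigma$ be the fixed set of the $\sigma$-piece containing $b_\Lambda$. For each $j\in[s]$, let $F_{\sigma,j}$ be the set of coordinates queried on input $b_\Lambda$ by the tree for bit $j$ of $D_\sigma$ on the class containing $b_\Lambda$. If $\Gamma$ is not regular, or $b_\Lambda$ was discarded for $\sigma$, let these sets be empty. All the sets are determined by $(X,Y,b,\Lambda)$, and
\[|F_\sigma|\leq P,\qquad|F_{\sigma,j}|\leq k.\]

\medskip\noindent
\emph{Step 3: the search rarely meets the index $I$.}
Let $\sigma^*$ be the string sent, and $J^*$ the set of addresses read, on input $(q,X)$. Let $\mathcal B$ be the event that at least one of the following occurs:
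\begin{enumerate}
\item[(i)] $\Gamma$ is not regular;
\item[(ii)] $b_\Lambda$ was discarded for some $\sigma$;
\item[(iii)] $I\in F_{\sigma^*}$;
\item[(iv)] $I\in F_{\sigma^*,j}$ for some $j\in J^*$.
\end{enumerate}
Under $\mathsf P_0$, event (i) has probability at most $\ve$, and event (ii) at most $2\cdot2^a\eta=2\ve$.

Let $\mathsf Q'$ be defined like $\mathsf Q$, except that $q$ is obtained from $y_I$ instead of $z_I^1$. These two points coincide when $b_I=0$. Hence $\mathsf P_0$ is $\mathsf Q'$ conditioned on $\{I\in\Lambda,\ b_I=0\}$, and $\mathsf P_0\leq(2/\lambda)\mathsf Q'$. Under $\mathsf Q'$ the Ghost Lemma applies to (iii) and to (iv), with $\zeta=(b,\Lambda)$, because $\sigma^*$ and $J^*$ depend only on $(q,X)$. Consequently
\begin{equation}\label{eq:bad}
\mathsf P_0[\mathcal B]\leq3\ve+\frac2\lambda\Bigl(\Phi_\rho(2^a,1,P/n)+\Phi_\rho(M,t,k/n)\Bigr).
\end{equation}

\medskip\noindent
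\emph{Step 4: otherwise, it learns almost nothing about $b_I$.}
Fix $(\Gamma,I,q)$ with $\Gamma$ regular and $I\in\Lambda$. Suppose the query sends $\sigma$ on one dataset. By induction on the messages, it also sends $\sigma$ on every dataset with the same value of $R_\sigma$. So on any $\sigma$-piece, the equality $\sigma^*=\sigma$ holds either everywhere or nowhere. In the first case call the piece \emph{active}. The active pieces, taken over all $\sigma$, are disjoint, and they cover every $b_\Lambda$ for which (ii) fails.

Let $B$ be an active piece. If its fixed set contains $I$, then $B$ lies within $\mathcal B$. Suppose it does not. The routing messages are constant on $B$. Replace each probe of the search by the decision tree for the bit probed. We obtain a decision tree of depth at most $tk$ in $b_\Lambda$, whose leaf determines the view on $B$. On $B$, event (iv) says exactly that this tree queries $b_I$. Therefore
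\[B\cap(E\setminus\mathcal B)=B\cap W,\]
where $W$ is a union of leaves whose paths do not query $b_I$.

Let $U$ be the subcube from Lemma \ref{l:dense}(b). Both $U$ and $W$ are invariant under flipping $b_I$. So $W\cap\{b_I=0\}$ and $W\cap\{b_I=1\}$ have equal $\Pr_U$-probability. Each is decided by a tree of depth at most $tk+1$, and the lemma gives
\[\Pr\nolimits_B[W,\ b_I=0]-\Pr\nolimits_B[W,\ b_I=1]\leq2\delta(tk+1)=2\ve.\]
Sum over the active pieces, weighted by their measures, and average over $(\Gamma,I,q)$. Since $\mathsf P[b_I=0]=\mathsf P[b_I=1]=1/2$, we get $\mathsf P_0[E\setminus\mathcal B]-\mathsf P_1[E\setminus\mathcal B]\leq4\ve$. Hence
\[\mathsf P_0[E]-\mathsf P_1[E]\leq\mathsf P_0[\mathcal B]+4\ve,\]
and \eqref{eq:bad} completes the proof.
\end{proof}

Here is the consequence for exact search. Bound \eqref{eq:intro} is its case $a=p=0$.

\begin{theorem}\label{th:exact}
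There is an absolute constant $C$ with the following property. Let $d=\omega(\log n)$ and $d=n^{o(1)}$. Suppose a possibly randomized scheme with parameters $(a,p,s,t,S,h)$ and space $M$ solves exact search on the uniform workload with probability $\Omega(1)$. Then
\[(t+1)(p+1)=\Omega\left(\frac{n^{1-3\sqrt{(\log M)/d}}}{d^8\,(C\log S)^{h+2}}\right).\]
The same bound holds for a scheme that decides whether $\dist(q,X)\leq r_*$, with error at most $1/3$ on every input, where $r_*$ is the radius from Lemma \ref{l:radius}(b).
\end{theorem}

\begin{proof}
We may assume $\gamma<1$, as otherwise the claim is trivial. Then $a\leq\log M\leq d$. Take $\ve=(d+1)^{-4}$ in Theorem \ref{th:main}, so that $m=O(hkd(p+1))$. Put $\kappa=(24C_0\log S)^{h+2}$. Since $h\leq2^h$ and $k\leq3\log S$,
\[\frac P\lambda=\frac{(4C_0k)^h\,m\,(tk+1)}{\ve}=O\bigl(\kappa\,d^5(t+1)(p+1)\bigr).\]
As $tk\leq P$, Lemma \ref{l:phi} shows that whenever $\rho^2\leq3(\ln n)/d$,
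\begin{equation}\label{eq:adv}
\Delta_\rho\leq7(d+1)^{-4}+O\bigl(\kappa\,d^5(t+1)(p+1)\,n^{\gamma-1}\bigr).
\end{equation}
By Lemma \ref{l:radius}(a), the probability of success is at most
\[o(1)+O\bigl(\kappa\,d^8(t+1)(p+1)\,n^{\gamma-1}\bigr),\]
which proves the first claim.

For the second, take $\rho^2=3(\ln n)/d$. By Lemma \ref{l:radius}(b), with probability $1-o(1)$ the correct answer is ``no'' on the uniform workload and ``yes'' on the planted one. Hence $\Delta_\rho\geq1/3-o(1)$ for some choice of the random bits of the scheme, and \eqref{eq:adv} applies.
\end{proof}

\begin{corollary}
Let $p=n^{o(1)}$, and allow cells of $n^{o(1)}$ bits. Fix $0<\eta<1$, and consider schemes that solve exact search on the uniform workload with probability $\Omega(1)$.
\begin{enumerate}
\item[(a)] If the space and the circuit size are polynomial in $n$, and $h\leq(1-\eta)\log n/\log\log n$, then the query time is at least $n^{\eta-o(1)}=d^{\omega(1)}$. Thus Conjecture \ref{conj} holds for all schemes built by such circuits.
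\item[(b)] A shallow scheme with space $2^{o(d)}$ has query time at least $n^{1-o(1)}$. A shallow scheme with query time at most $n^{1-\eta}$ has space at least $2^{(\eta^2/9-o(1))d}$.
\end{enumerate}
\end{corollary}

\begin{proof}
In (a), $\gamma=o(1)$ and $(C\log S)^{h+2}\leq n^{1-\eta+o(1)}$. In (b), $(C\log S)^{h+2}=n^{o(1)}$, so the query time is at least $n^{1-\gamma-o(1)}$.
\end{proof}

For approximate search the correlation is a constant, and we use $\Phi_\rho$ without simplification.

\begin{theorem}\label{th:approx}
Fix $c>1$ and $\xi,\tau\geq0$, and let $d=\omega(\log n)$, $d=n^{o(1)}$. Suppose a possibly randomized shallow scheme solves $c$-approximate search with probability $\Omega(1)$ on every input, with $M\leq n^{1+\xi+o(1)}$ and $t\leq n^{\tau+o(1)}$. If it has a routing stage, suppose that $a=o(\log n)$ and $(t+1)(p+1)\leq n^{1-\Omega(1)}$. Then
\[c\sqrt\tau+(c-1)\sqrt\xi\geq\sqrt{2c-1}.\]
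For the Euclidean distance, the same holds with $c^2$ in place of $c$.
\end{theorem}

\begin{proof}
If $\tau\geq1$ there is nothing to prove. So in all cases we may assume $(t+1)(p+1)\leq n^{1-\Omega(1)}$.

Fix $\rho$ with $1-1/c<\rho<1$. In the planted workload, with probability $1-o(1)$, the planted point is at distance $(1-\rho+o(1))d/2$ from $q$, and all others are at distance at least $(1-o(1))d/2$. The planted point is then the only valid answer. By \eqref{eq:planted}, $\Delta_\rho=\Omega(1)$ for some choice of the random bits.

Apply Theorem \ref{th:main} with $\ve=1/\log n$. As the scheme is shallow, $k$, $2^h$ and $1/\lambda$ are $n^{o(1)}$, and so $P\leq n^{1-\Omega(1)}$. Taking $u=1$ shows that $\Phi_\rho(2^a,1,P/n)\leq n^{-\Omega(1)}$. It follows that $\Phi_\rho(M,t,k/n)\geq n^{-o(1)}$. Therefore, for every fixed $u>0$,
\[\frac{u(1+\xi)+\tau}{1+u}\geq\frac{u}{u+\rho^2}.\]
Clearing denominators and dividing by $u$ gives
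\[\xi u+\frac{\tau\rho^2}{u}+\rho^2\xi+\tau\geq1-\rho^2.\]
The infimum of the left side over $u>0$ is $(\sqrt\tau+\rho\sqrt\xi)^2$. Take square roots, let $\rho$ decrease to $1-1/c$, and multiply by $c$.

Finally, on $\{0,1\}^d\subseteq\mathbb R^d$ the Hamming distance is the square of the Euclidean distance.
\end{proof}

Three remarks help to place these results.

(1) The curve in Theorem \ref{th:approx} is the one attained in \cite{ALRW}. On the planted workload it is attained already by their data-independent scheme, which stores short lists as in Example \ref{ex:lists}. At $\xi=\tau$ it gives the exponent $1/(2c-1)$ of optimal data-dependent hashing.

(2) Some restriction on preprocessing is necessary in Theorem \ref{th:approx}. McCauley \cite{McCauley} improved on the scheme of \cite{ALRW} at nearly linear space by using tables for function inversion. By our theorem, no shallow construction can go below the curve.

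(3) With $t=0$, Theorem \ref{th:exact} concerns the routing stage alone. By Example \ref{ex:learned}, it then gives the bound $\Omega(d/\log s')$ of \cite{BR} for unrestricted structures with $s'$ cells of $n^{o(1)}$ bits.

\section{Conclusion}

For shallow schemes, the curse of dimensionality is a property of the stored index, and no way of searching removes it. This includes randomized search, aggressive pruning and walks on the Delaunay graph, the cases left open in \cite{Pestov}, as long as the underlying structure is shallow. Our domain is the Hamming cube, as in Conjecture \ref{conj}, while the theorem of \cite{Pestov} covers general concentrated spaces.

The depth in our result is the limit of the method, up to a constant factor. The proof rests on the fact that circuits of small depth are insensitive to a typical single input \cite{LMN}. In depth $O(\log n/\log\log n)$, polynomial size circuits compute the parity of $n$ bits. They can then build any polynomial size table whose bits have the form $\sum_ig(x_i)\bmod 2$, and such a bit may react to every datapoint. Strong lower bounds for linear data structures are known to have consequences for matrix rigidity \cite{DGW}, which suggests that this next case is a hard one.

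A counterexample to Conjecture \ref{conj} would therefore need two features. By Theorem \ref{th:exact}, its index could not be built in small depth. By Theorem \ref{th:local}, its search could not justify its answers one short record at a time. Whether a scheme with both features can defeat the curse remains open.

\end{document}
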